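\documentclass{amsart}
\usepackage{amssymb}
\usepackage{bussproofs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\negx}{\overline{x}}
\newcommand{\negs}{\overline{\sigma}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\lev}{\mathrm{lev}}

\title[The Deep End of the Pool]{The Deep End of the Pool:\\
Pool Resolution Simulates Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that pool resolution, defined as regular tree-like degenerate
resolution with lemmas, polynomially simulates resolution. The
simulation applies to every set of clauses, adds no variables, and uses
only input lemmas. This answers a question left open by Buss and
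Ko{\l}odziejczyk. Our refutations derive lemmas that disagree with the
branch on which they are derived, and we show that this is unavoidable.
Without it, and in particular in regWRTL and regRTI, a polynomial
simulation of refutations of size~$S$ needs $S^{1-o(1)}$ restarts.
\end{abstract}

\maketitle

\begin{flushright}
{\it ``I wish I hadn't cried so much!'' said Alice,\\
as she swam about, trying to find her way out.}\\
{\sl The Pool of Tears; Alice's Adventures in Wonderland}\\
Lewis Carroll
\end{flushright}

\section{Introduction}\label{sec:intro}

A clause learning SAT solver that reports unsatisfiability has
implicitly found a resolution refutation~\cite{BKS}. Conversely, a
solver that makes the right decisions can follow any resolution
refutation with polynomial overhead, provided that it restarts
frequently~\cite{PD,AFT}. Several proof systems were introduced in order
to study what happens without restarts: pool
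resolution~\cite{VG,HBPV}, and the systems regRTI, regWRTI and regWRTL
of~\cite{BHJ}. They all lie between regular resolution and resolution,
which are exponentially far apart~\cite{AJPU}. The main question about
them has been whether they polynomially simulate resolution.

Earlier work approached this question in two ways. One is to change the
formula. After suitable new variables are added, resolution can be
simulated without restarts~\cite{HBPV,BHJ,BS}, and even by regular
resolution~\cite{BY}. The other is to examine the formulas known to be
hard for regular resolution. Bonet, Buss and Johannsen~\cite{BBJ} found
short pool refutations of the guarded graph and guarded pebbling
principles, and Buss and Ko{\l}odziejczyk~\cite{BK} did so for the Stone
principles. The latter paper raised the possibility of a general
simulation and left it open. See~\cite{LFVPG} for further work on
restarts.

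We show that pool resolution, as defined in~\cite{BK}, does polynomially
simulate resolution. The proof is short. It uses a freedom in the
definition that a depth-first solver does not have: a subderivation that
is later discarded may contain clauses that are true under the current
branch. The longer part of the paper shows that this freedom decides the
matter. Once it is removed there is no polynomial simulation, unless the
number of restarts is almost as large as the refutation being simulated.

We now give the definitions and then state the theorems.

A \emph{clause} is a set of literals that does not contain both a
variable and its negation. We write $\var(C)$ for the set of variables
of~$C$. Logarithms are to base~$2$.

\begin{defi}\label{def:rules}
Let $A$ and $B$ be clauses and let $x$ be a literal with $\negx\notin A$
and $x\notin B$. The following rules infer a clause~$C$ from the left
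premise~$A$ and the right premise~$B$. We call $x$ the \emph{pivot}.
\begin{description}
\item[Resolution] This requires $x\in A$ and $\negx\in B$, and gives
$C=(A\setminus\{x\})\cup(B\setminus\{\negx\})$.
\item[w-resolution] This gives the same~$C$, without the requirement.
\item[Degenerate resolution] If $x\in A$ and $\negx\in B$, then $C$ is
the resolvent. If exactly one premise mentions the variable of~$x$, then
$C$ is the other premise. If neither does, then $C$ may be either premise.
\end{description}
A \emph{resolution refutation} of a set of clauses~$\Gamma$ is a
sequence $C_1,\dots,C_s$ ending in the empty clause, in which every
clause belongs to~$\Gamma$ or is a resolvent of two earlier ones. Its
\emph{size} is~$s$.
\end{defi}

\begin{defi}\label{def:pool}
A \emph{regular tree with lemmas} over~$\Gamma$ is an ordered binary tree
whose nodes are labeled with clauses, subject to three conditions.
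\begin{enumerate}
\item The clause of a leaf belongs to~$\Gamma$, or is a \emph{lemma},
that is, the clause of a node that comes earlier in postorder.
\item The clause of an internal node is inferred from the clauses of its
children by a rule of Definition~\ref{def:rules}, with a pivot on a
variable of~$\Gamma$.
\item No two nodes on a path have pivots on the same variable.
\end{enumerate}
Its \emph{size} is the number of nodes, and it is a \emph{refutation} if
the clause of its root is empty. It is a \emph{pool} derivation if it
uses degenerate resolution, and a \emph{regWRTL} derivation if it uses
w-resolution. An \emph{input lemma} is one that is derived by a subtree
in which every internal node has a leaf as a child. The system
\emph{regWRTI} is regWRTL restricted to input lemmas, and \emph{regRTI}
is regWRTI restricted to the resolution rule.
\end{defi}

This is the definition of pool resolution in~\cite{BK}. In~\cite{BBJ} it
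is called degenerate pool resolution and is attributed
to~\cite{VG,HBPV}. The next definition names the condition on which our
results turn.

\begin{defi}
A regular tree with lemmas is \emph{consistent} if, at each internal
node with pivot~$x$, no clause in the left subtree contains~$\negx$ and
no clause in the right subtree contains~$x$.
\end{defi}

\begin{prop}\label{prop:consistent}
Every regWRTL derivation is consistent.
\end{prop}
\begin{proof}
A w-resolution inference removes only literals on its pivot variable. By
regularity, an occurrence of $\negx$ in the left subtree would therefore
reach the left premise, which is forbidden. The right subtree is
symmetric.
\end{proof}

Van Gelder~\cite{VG} describes pool resolution by a recursive procedure,
which handles only clauses contained in the current pool of literals.
Derivations produced in that way are consistent.
Definition~\ref{def:pool} does not impose consistency, and it follows
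from our two theorems that imposing it gives a strictly weaker system.

\begin{defi}
A \emph{refutation with $r$ restarts} is a sequence of $r+1$ regular
trees with lemmas, the last of which has the empty clause at its root,
where each tree may also use any clause of an earlier tree as a lemma.
Its size is the total number of nodes. It is consistent if each of the
trees is.
\end{defi}

By making each inference a tree of its own, we can view a resolution
refutation of size~$S$ as a regRTI refutation of size at most $3S$ with
fewer than $S$ restarts. Our main results are as follows.

\begin{thm}\label{thm:pool}
If $\Gamma$ has a resolution refutation of size~$s$, then $\Gamma$ has a
pool refutation of size $O(s^4)$ that uses only input lemmas. The pool
refutation can be constructed in polynomial time. Hence pool resolution
and resolution are polynomially equivalent.
\end{thm}

\begin{thm}\label{thm:lower}
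For infinitely many~$S$ there is an explicit set~$\Gamma$ of at most $S$
clauses in $S^{o(1)}$ variables with the following properties.
\begin{enumerate}
\item[(a)] $\Gamma$ has a resolution refutation of size at most~$S$.
\item[(b)] Every consistent refutation of~$\Gamma$ of size~$T$ with $r$
restarts satisfies
\[
(r+1)\,T^{\gamma}\;\ge\;S^{1-o(1)},
\qquad\text{where }\;
\gamma=O\!\left(\frac{\log\log\log S}{\log\log S}\right).
\]
\end{enumerate}
\end{thm}

\begin{cor}
For each fixed $\varepsilon>0$, consistent refutations of these formulas
with at most $S^{1-\varepsilon}$ restarts have size
$S^{\Omega(\log\log S/\log\log\log S)}$. In particular, none of regRTI,
regWRTI and regWRTL polynomially simulates pool resolution.
\end{cor}

Thus the simulation of regWRTL by pool resolution noted in~\cite{BK} has
no converse. Theorem~\ref{thm:lower} also compares restart policies for
depth-first clause learning, which is the kind of search that regWRTI
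captures~\cite{BHJ}. A policy that makes $T^{\alpha}$ restarts in $T$
steps needs time $S^{1/\alpha-o(1)}$. A geometric policy, which makes
$O(\log T)$ restarts, needs superpolynomial time. (An interrupted search
leaves at most one completed subtree per variable. Counting these as
separate trees changes $r$ only by a factor~$S^{o(1)}$.)

Section~\ref{sec:side} contains a preliminary construction.
Theorems \ref{thm:pool} and~\ref{thm:lower} are proved in Sections
\ref{sec:pool} and~\ref{sec:lower}.

Both proofs start from the same observation. A complete tree on $\log s$
variables has $s$ leaves, so it has room to carry out the $s$ inferences
of a refutation one at a time. The simulations in \cite{HBPV,BHJ,BS}
create such room with new variables. If we use variables of~$\Gamma$
instead, we can no longer resolve on them, and the refutation splits
into one version for each assignment to them. A consistent tree can work
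at each leaf only on the version belonging to that leaf, so it seems to
gain nothing. A pool derivation can work on all the versions at every
leaf.

The lower bound uses several known tools. These are the reuse of a small
set of variables through parities, due to Razborov~\cite{Ra} and applied
to proof depth in~\cite{FPR}; the designs of Nisan and
Wigderson~\cite{NW}; random restrictions of xor-ified formulas, as
in~\cite{Be}; and an adversary argument in the style of~\cite{AD}.

\section{Refutations with side literals}\label{sec:side}

Let $\pi=C_1,\dots,C_s$ be a resolution refutation of~$\Gamma$. If $C_i$
is obtained by resolution, let $p_i$ be the variable resolved on. Fix a
set~$V$ of variables. For an assignment~$\sigma$ to~$V$, let $\negs$ be
the clause consisting of the $|V|$ literals that $\sigma$ makes false.

The next lemma is the usual restriction of~$\pi$ by~$\sigma$, except
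that false literals are kept as side literals. The point for us is that
step~$i$ resolves on the same variable for every~$\sigma$.

\begin{lem}\label{lem:side}
For each $\sigma$ and each $i$ such that $\sigma$ does not
satisfy~$C_i$, there is a clause $C_i^\sigma\subseteq C_i\cup\negs$ for
which one of the following holds.
\begin{enumerate}
\item[(a)] $C_i^\sigma\in\Gamma$.
\item[(b)] $C_i^\sigma=C_a^\sigma$ for some $a<i$.
\item[(c)] $p_i\notin V$, and $C_i^\sigma$ is the resolvent on~$p_i$ of
$C_a^\sigma$ and $C_{a'}^\sigma$ for some $a,a'<i$.
\end{enumerate}
In particular, $C_s^\sigma\subseteq\negs$.
\end{lem}
\begin{proof}
We use induction on~$i$. Note that $C_i\cup\negs$ is a clause, because
$\sigma$ does not satisfy~$C_i$. If $C_i\in\Gamma$, let
$C_i^\sigma=C_i$. Otherwise $C_i$ is the resolvent of some $C_a\ni x$
and $C_{a'}\ni\negx$.

If $p_i\in V$, we may assume by symmetry that $x\in\negs$. Then $\sigma$
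does not satisfy~$C_a$, and we let $C_i^\sigma=C_a^\sigma$. If
$p_i\notin V$, then $\sigma$ satisfies neither premise. We let
$C_i^\sigma$ be whichever of $C_a^\sigma$ and $C_{a'}^\sigma$ does not
mention~$p_i$, or their resolvent if both mention it.
\end{proof}

\section{The pool refutation}\label{sec:pool}

We now prove Theorem~\ref{thm:pool}. The initial clauses that occur
in~$\pi$ are unsatisfiable, so the sum of $2^{-|C|}$ over them is at
least~$1$. Hence one of them, say~$E$, has $k\le\log s$ literals. Put
$t=\lceil\log s\rceil$ and $m=k+t$, so that $2^m\le 2s^2$.

If $\Gamma$ has at most $2m+1$ variables, then it has a regular
tree-like refutation of size less than $2^{2m+2}\le16s^4$, and we are
done. So assume that it has at least $2m+2$ variables. Choose a set~$Y$
of $t$ variables outside $\var(E)$, and apply Lemma~\ref{lem:side} with
\[
V=\var(E)\cup Y .
\]
We first build a derivation of~$E$ that learns all the
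clauses~$C_i^\sigma$ on the way. We then place it at the left edge of a
decision tree on~$V$.

\subsection*{One step of all the versions}
For each $i\le s$ we define a tree~$R_i$ with root clause~$E$. If
case~(c) of Lemma~\ref{lem:side} does not occur for this~$i$, then $R_i$
is a single leaf~$E$. Otherwise choose a set~$U$ of $m$ variables and one
further variable~$y$, all outside $V\cup\{p_i\}$. For each $\sigma$ in
case~(c), form the derivation
\begin{equation}\label{eq:gadget}
\AxiomC{$C_a^\sigma$}
\AxiomC{$C_{a'}^\sigma$}
\RightLabel{$p_i$}
\BinaryInfC{$C_i^\sigma$}
\AxiomC{$E$}
\RightLabel{$y$}
\BinaryInfC{$E$}
\DisplayProof
\end{equation}
For the last inference, take as pivot a literal~$x$ on~$y$ with
$\negx\notin C_i^\sigma$. Since $E$ does not mention~$y$, degenerate
resolution permits the conclusion~$E$ whether or not $x\in C_i^\sigma$.

Take a complete binary tree of depth~$m$ whose levels have the variables
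of~$U$ as pivots, and label every node with~$E$. All of its inferences
are valid, because $E$ mentions no variable of~$U$. Index its $2^m$
leaves by the assignments~$\sigma$. For each $\sigma$ in case~(c),
replace the corresponding leaf by~\eqref{eq:gadget}. The result
is~$R_i$. It is regular, has size $O(2^m)$, and has no pivot on a
variable of~$V$.

\subsection*{All the steps}
Next take a complete binary tree of depth~$t$ with the variables of~$Y$
as pivots, again with every node labeled~$E$. It has at least $s$
leaves. For $i=1,\dots,s$, replace the $i$-th leaf from the left
by~$R_i$, and call the result~$R^*$.

The tree $R^*$ is regular, its root clause is~$E$, and it has no pivot
on $\var(E)$. By Lemma~\ref{lem:side} and induction on~$i$, each clause
$C_i^\sigma$ belongs to~$\Gamma$ or is derived in one of
$R_1,\dots,R_i$ by a single inference from two leaves. So the leaves
$C_a^\sigma$ and $C_{a'}^\sigma$ in~\eqref{eq:gadget} are initial
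clauses or input lemmas. Once $R^*$ has been traversed, the same is true
of every~$C_s^\sigma$.

\subsection*{The skeleton}
Finally, take a complete decision tree on~$V$. At a node with pivot~$x$,
the left branch sets $x$ false and the right branch sets $x$ true. Let
the pivots of the first $k$ levels be the literals of~$E$, and let those
of the remaining levels be the variables of~$Y$. The leftmost node at
depth~$k$ is reached by falsifying~$E$; replace its subtree by~$R^*$.
Each remaining leaf corresponds to an assignment~$\sigma$ and comes
after~$R^*$ in postorder. Label it with~$C_s^\sigma$.

Label the other nodes by degenerate resolution, working toward the root.
We claim that every literal in the clause of a skeleton node is made
false by the path to that node. This holds for $E$ and for
each~$C_s^\sigma$. Suppose that it holds for the premises $A$ and~$B$ of
a node with pivot~$x$. Then $\negx\notin A$ and $x\notin B$, so the rule
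applies, and in every case the conclusion is contained in
$(A\setminus\{x\})\cup(B\setminus\{\negx\})$. This proves the claim, and
it follows that the clause of the root is empty.

The pivots on the path to~$R^*$ are on $\var(E)$, so the whole tree is
regular. Its size is $O(2^t2^m)=O(s^3)$, and the construction plainly
takes polynomial time. This proves Theorem~\ref{thm:pool}.\qed

\medskip

Degenerate resolution is sometimes defined with a fixed rule for
choosing between two premises that both lack the pivot. The simulation
remains polynomial for any such rule. To see this, stop each
version~$\sigma$ at the first~$i$ with $C_i^\sigma\subseteq\negs$, and
postpone that last inference to the leaf~$\sigma$ of the skeleton. Every
clause derived earlier has a variable outside~$V$, and we use this
variable as~$y$ in~\eqref{eq:gadget}. The conclusion~$E$ is then forced.
To keep $y$ out of~$U$, add one variable to~$Y$ and carry out each
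step~$i$ in two trees with disjoint sets~$U$. Ties now occur only
between two copies of~$E$.

Note that the refutation is in general not consistent, since the clauses
$C_i^\sigma$ in~$R_i$ contain variables of~$V$ with both signs.

\section{The regWRTL lower bound}\label{sec:lower}

This section proves Theorem~\ref{thm:lower}. The formula says that truth
is passed along a very long sequence of layers. We give each clause a
level, which measures how many layers it accounts for. The formula is
arranged so that the level can rise only a little in any stretch of
reasoning that avoids a moderately large set of variables. In a
consistent tree, a lemma passed from a left subtree to its right sibling
must avoid the pivot between them. Together these two facts limit the
progress that can be made in one tree.

\subsection*{The formula}
Let $b$ be a sufficiently large integer, and put
\[
Q=b^3,\quad h=b^7,\quad j=8b^9,\quad d=b^{10},\quad k=8b^{13},\quad
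w=b^{16},\quad q=2^{b^5}.
\]
We have not tried to optimize these values. They satisfy
\begin{equation}\label{eq:params}
Qd=Q^2h=k/8,\qquad Qk=hj=8w,\qquad j=8Q^3 .
\end{equation}

The variables are divided into $n=kq$ \emph{blocks} of $b$ variables
each. The \emph{value} of a block is the parity of its variables. We use
$\alpha$ for an assignment of values in~$\F_2$ to all the blocks.

Let $L=q^d/2^j-1$. A \emph{token} is a pair $v=(i,a)$ with $0\le i\le L$
and $a\in\F_2^j$, and $i$ is its \emph{layer}. The \emph{sink} is the
token $(L,0)$. Identify the blocks with the elements of $P\times\F_q$,
where $P\subseteq\F_q$ has size~$k$. Identify the $q^d$ tokens with the
polynomials over~$\F_q$ of degree less than~$d$, and let $N(v)$ be the
graph of~$v$ on~$P$. Thus $N(v)$ is a set of $k$ blocks, and
\[
|N(v)\cap N(v')|<d\qquad\text{for } v\ne v'.
\]
A token $v$ is \emph{true} under~$\alpha$ if the values of the blocks
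in $N(v)$ sum to~$1$, and \emph{false} otherwise.

Each layer $i\ge1$ has a \emph{selector}~$Z_i$, which is an ordered set
of $j$ blocks. We write $c_i\in\F_2^j$ for the vector of their values.
Put $g=(2h+1)\binom nj$. We choose the selectors so that:
\begin{enumerate}
\item[(Z1)] $Z_i$ and $Z_{i'}$ are disjoint whenever $0<|i-i'|\le2h$.
\item[(Z2)] Every set of $j$ blocks occurs among any $g$ consecutive
selectors.
\end{enumerate}
To do this, let the layers divisible by $2h+1$ run cyclically through
all sets of $j$ blocks. Then choose the other selectors greedily, which
is possible because $n\ge(4h+1)j$.

\begin{defi}
The formula $\Gamma$ expresses the following constraints.
\begin{itemize}
\item Each token in layer~$0$ is true.
\item For each $i\ge1$ and $a,c\in\F_2^j$: if $c_i=c$ and $(i-1,a+c)$ is
true, then $(i,a)$ is true.
\item The sink is false.
\end{itemize}
Each constraint involves at most $2k+j$ blocks. For each assignment to
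all the variables of these blocks that violates the constraint, $\Gamma$
has one clause excluding that assignment.
\end{defi}

Let $S=q^d\,2^{(2k+j)b+j+2}$, so that $\log S=b^{15}+O(b^{14})$. Then
$\Gamma$ has at most $S$ clauses and $nb=S^{o(1)}$ variables.

The statement that a token~$v$ is true is expressed by fewer than
$2^{kb}$ clauses on the variables of~$N(v)$. We derive a subclause of
each of these, layer by layer. For $v=(i,a)$ with $i\ge1$, start from an
assignment falsifying such a clause. Query the variables of~$Z_i$, and
then those of $N(v')$, where $v'=(i-1,a+c_i)$. Each branch falsifies an
initial clause or a clause already derived for~$v'$. So this decision
tree gives a derivation of size less than $2^{(j+k)b+1}$. A last decision
tree on the variables of the sink gives the empty clause. The total size
is at most~$S$, which proves part~(a).

\subsection*{Safe sets of tokens}
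A \emph{pair} consists of a lower token $(p,a)$ and an upper token
$(p',a')$ with $0<p'-p\le h$. It \emph{crosses} the layers
$p+1,\dots,p'$. It is \emph{linked} under~$\alpha$ if
\[
a+a'=c_{p+1}+\dots+c_{p'} .
\]
If a pair is not linked, then this equation fails in some coordinate. We
call that coordinate of the right-hand side a \emph{witness} for the
pair. A witness is a sum of at most $h$ block values, and the pair
remains unlinked as long as this sum is unchanged.

\begin{defi}
A set $H$ of tokens is \emph{$\ell$-safe} under~$\alpha$ if
\begin{enumerate}
\item[(i)] the sink is in $H$ and is false,
\item[(ii)] every false token of~$H$ is in a layer $\ge\ell$, and
\item[(iii)] no linked pair in~$H$ has a true lower token and a false
upper token.
\end{enumerate}
\end{defi}

Let $X$ be a set of blocks. A layer $i$ is \emph{open} for~$X$ if
$|Z_i\setminus X|\ge j/2$. If $|X|\le w$, then any $h$ consecutive layers
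include an open one, by (Z1) and $hj/2>w$.

\begin{lem}\label{lem:add}
Suppose that $|X|\le w$, that $|H|<Q$, and that $H$ is $\ell$-safe
under~$\alpha$. Let $v\notin H$ satisfy $|N(v)\cap X|<k/2$. Then we can
change $\alpha$ outside~$X$ so that $H\cup\{v\}$ becomes
$(\ell-h)$-safe. If $1\le\ell\le L$ and layer~$\ell$ is open for~$X$, we
can make it $\ell$-safe.
\end{lem}
\begin{proof}
Let $p$ be the layer of~$v$. We first describe how to \emph{cut} at an
open layer~$i$ with $p-h<i\le p+h$. Consider the changes to~$\alpha$ that
are confined to $Z_i\setminus X$ and preserve both the truth value of
each token of~$H$ and one witness for each unlinked pair in~$H$. Every
such change keeps $H$ $\ell$-safe. These changes form a vector space of
dimension at least $j/2-Q^2$, so they give more than $Q$ different values
to~$c_i$. By~(Z1), they affect no other $c_{i'}$ with $p-h<i'\le p+h$.
Thus a pair that contains~$v$ and crosses~$i$ is linked for at most one
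of these values. We can therefore choose a change after which no pair in
$H\cup\{v\}$ that contains~$v$ and crosses~$i$ is linked. The other pairs
containing~$v$ keep their status.

Next we choose a truth value for~$v$. Let $H^+$ be the set of false
tokens of~$H$ above~$v$ that are linked to~$v$. Let $H^-$ be the set of
true tokens of~$H$ below~$v$ that are linked to~$v$. If $H^+$ is empty,
choose true. If $H^+$ is nonempty and $H^-$ is empty, choose false; in
this case $p\ge\ell-h$.

Suppose that both are nonempty, and let $v^+$ and $v^-$ be their members
nearest to~$v$, in layers $p^+$ and~$p^-$. Then $p^+-p^->h$, since
otherwise $v^-$ and $v^+$ would form a linked pair violating~(iii). So
there is an open layer~$i$ with $p^-<i\le p^+$, and we cut there. Because
$v^+$ and $v^-$ were nearest, this empties $H^-$ if $i\le p$, and it
empties $H^+$ if $i>p$. We then choose as before.

Now suppose that layer~$\ell$ is open. If $p\ge\ell$, the choice above
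already respects~(ii) for~$\ell$. If $p<\ell$, then every pair formed by
$v$ and a false token of~$H$ crosses~$\ell$. If there is such a pair, we
cut at~$\ell$. Then $H^+$ is empty, and we choose true.

It remains to give $v$ the chosen value. Fix a witness for each unlinked
pair in $H\cup\{v\}$. These witnesses involve at most $Q^2h=k/8$ blocks.
The sets $N(v')$ for $v'\in H$ cover at most $Qd=k/8$ blocks of~$N(v)$,
and $X$ covers fewer than $k/2$. So some block of $N(v)$ is of none of
these three kinds, and we flip its value if necessary. This changes no
token of~$H$ and links no unlinked pair in $H\cup\{v\}$.
\end{proof}

Let $H(X)$ consist of the sink and all tokens~$v$ with
$|N(v)\cap X|\ge k/2$. If $Q$ tokens satisfied this inequality, then $X$
would have at least $Q(k/2-Qd)=3w$ elements. Hence
\begin{equation}\label{eq:heavy}
|H(X)|\le Q\qquad\text{whenever } |X|\le w+1 .
\end{equation}

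\subsection*{A sparse restriction}
Fix a consistent refutation~$R$ of~$\Gamma$ of size~$T$ with $r$
restarts, and put
\[
\gamma=\frac{6\log\log b}{\log b}.
\]
This has the order stated in the theorem. Part~(b) is trivial if
$T>S^{\log b}$, so assume otherwise. Put
\[
\tau=\log\max(T,S),\qquad W=2b(\tau+2),\qquad
t=\lceil 4\tau/\log b\rceil .
\]
Then $b^{15}\le\tau\le2b^{15}\log b$. For a node~$u$ of~$R$, let $K(u)$
be the set of pivot variables of the proper ancestors of~$u$. By
regularity, $|K(u)|$ is the depth of~$u$, and no variable of $K(u)$ is a
pivot in the subtree of~$u$.

Choose one variable in each block, uniformly and independently, and give
it a uniformly random value. We call these variables \emph{fixed} and the
others \emph{free}. A clause \emph{survives} if none of its literals is
made true.

\begin{lem}\label{lem:good}
The restriction can be chosen so that the following hold.
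\begin{enumerate}
\item[(R1)] Each surviving clause of~$R$ has at most $W$ literals.
\item[(R2)] Each surviving clause of~$R$ has at most $\tau+2$ fixed
variables.
\item[(R3)] For each node~$u$ and each clause~$C$ of~$R$, if
$K(u)\setminus\var(C)$ meets at least $t$ blocks, then it contains free
variables from at least $j$ blocks.
\end{enumerate}
\end{lem}
\begin{proof}
If a clause has $e$ literals in some block, then the restriction
satisfies one of them with probability $e/(2b)$. So a clause~$C$ survives
with probability at most $\exp(-|C|/(2b))$, and (R1) fails with
probability at most~$1/4$. Once the fixed variables have been chosen, a
clause containing $e$ of them survives with probability~$2^{-e}$. So (R2)
also fails with probability at most~$1/4$.

For (R3), given $u$ and~$C$, select $t$ variables of
$K(u)\setminus\var(C)$ from different blocks. The probability that fewer
than $j$ of them are free is at most
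\[
2^tb^{-(t-j)}\le b^j2^{-3\tau}\le2^{-2\tau-2}.
\]
There are at most $2^{2\tau}$ choices of $u$ and~$C$, so (R3) fails with
probability at most~$1/4$.
\end{proof}

From now on we fix such a restriction.

\subsection*{Levels}
For a surviving clause~$C$ of~$R$, let $X(C)$ be the set of blocks all
of whose free variables occur in~$C$. By~(R1),
$|X(C)|\le W/(b-1)\le w$. The restriction and the assignment
falsifying~$C$ together give a value to each block in~$X(C)$. We say that
$\alpha$ \emph{fits}~$C$ if it agrees with these values.

\begin{defi}
The \emph{level} $\lev(C)$ is the largest $\ell\in\{1,\dots,L\}$ such
that $H(X(C))$ is $\ell$-safe under some~$\alpha$ that fits~$C$. If there
is no such~$\ell$, then $\lev(C)=0$.
\end{defi}

The empty clause has level~$L$. A surviving clause~$C$ of~$\Gamma$ has
level~$0$. Indeed, the tokens of its constraint lie in $H(X(C))$, and
every $\alpha$ that fits~$C$ violates the constraint, so one of
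(i)--(iii) fails. Note also that $\lev(C')\ge\lev(C)$ if both clauses
survive and every free literal of~$C'$ belongs to~$C$.

Order the nodes of~$R$ tree by tree, and by postorder within each tree.
We shall walk backwards through~$R$, visiting only surviving clauses. A
\emph{move} is of one of two kinds. It goes from a leaf to an earlier
node with the same clause, or it goes from an internal node to a child
whose clause has no new variable except possibly the pivot variable. Each
subtree is an interval in the order, so a walk never returns to a subtree
that it has left. Regularity gives the following property.
\begin{enumerate}
\item[($*$)] If a walk is in the subtree of~$u$, and a variable of $K(u)$
is missing from the current clause, then that variable stays missing for
as long as the walk is in this subtree.
\end{enumerate}

\begin{lem}\label{lem:step}
Let $C$ be a surviving clause at an internal node, with $\lev(C)\ge1$.
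\begin{enumerate}
\item[(a)] There is a move to a child of level at least $\lev(C)-Qh$.
\item[(b)] If $1\le\ell\le\lev(C)$ and $Z_\ell\cap X(C)=\emptyset$, then
there is a move to a child of level at least~$\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
If a premise is a subclause of~$C$, move to it. Otherwise, whichever of
the three rules is used, the premises satisfy $A\subseteq C\cup\{x\}$
and $B\subseteq C\cup\{\negx\}$, and the variable of the pivot~$x$ does
not occur in~$C$. If this variable is fixed, move to $A$ when $x$ is
false and to $B$ when $x$ is true. The chosen premise survives and has no
new free literal, so the level does not decrease.

Suppose that the variable is free and lies in the block~$z$. Then both
premises survive. Let $X=X(C)$, and take an $\alpha$ that witnesses the
level of~$C$. Add the tokens of $H(X\cup\{z\})\setminus H(X)$ to $H(X)$
one at a time, using Lemma~\ref{lem:add}. The lemma applies
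by~\eqref{eq:heavy}, and there are at most $Q$ such tokens. We obtain
an~$\alpha'$ that fits~$C$ and under which $H(X\cup\{z\})$ is
$(\lev(C)-Qh)$-safe. In case~(b), layer~$\ell$ is open for~$X$, so we can
instead make this set $\ell$-safe.

Now choose a value for~$x$. If all the other free variables of~$z$ occur
in~$C$, choose it so that $z$ gets the value $\alpha'(z)$. Otherwise
choose it arbitrarily. Let $C'$ be $A$ if $x$ is false, and $B$ if $x$ is
true. Then $X(C')\subseteq X\cup\{z\}$ and $\alpha'$ fits~$C'$, so $C'$
has the required level.
\end{proof}

\begin{defi}
A node $u$ \emph{confines} a clause~$C$ if $K(u)\setminus\var(C)$
contains free variables from at least $j$ blocks.
\end{defi}

\begin{lem}\label{lem:escape}
Suppose that a walk is at a clause~$C$ in the subtree of~$u$, that $u$
confines~$C$, and that $\lev(C)\ge g$. Then the walk can be continued
until it leaves the subtree of~$u$, arriving at a clause of level greater
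than $\lev(C)-g$.
\end{lem}
\begin{proof}
Let $Z$ be a set of $j$ blocks, each of which has a free variable in
$K(u)\setminus\var(C)$. By~(Z2), $Z$ is the selector of a layer~$\ell$
with $\lev(C)-g<\ell\le\lev(C)$. By~($*$), every clause~$C'$ that the
walk reaches inside the subtree has $Z\cap X(C')=\emptyset$. So at
internal nodes, Lemma~\ref{lem:step}(b) keeps the level at least~$\ell$.
A leaf of level at least $\ell\ge1$ is not an initial clause, so from it
we can move to an earlier node with the same clause. Every move goes
backwards, so the walk eventually leaves the subtree.
\end{proof}

\subsection*{Finishing the proof}
We start a walk at the final empty clause and continue it in rounds for
as long as the level is at least~$g$. Suppose that round~$i$ begins at a
node~$u$ with clause~$C_i$. We define a node~$u_i$ and extend the walk as
follows.
\begin{itemize}
\item If $u$ does not confine~$C_i$, put $u_i=u$ and make one move. At an
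internal node we use Lemma~\ref{lem:step}(a), and at a leaf we move to an
earlier occurrence of~$C_i$.
\item Otherwise, let $u'$ be the first node on the path from the root
to~$u$ that confines~$C_i$. It is not the root, since the root has no
ancestors. Let $u_i$ be the parent of~$u'$, and use
Lemma~\ref{lem:escape} to leave the subtree of~$u'$.
\end{itemize}
A round lowers the level by at most~$g$, because $Qh\le g$. So there are
at least $\lfloor L/g\rfloor$ rounds. Each node serves as~$u_i$ in at
most three rounds, one of the first kind and one of the second kind for
each of its children.

In both cases, round~$i$ begins in the subtree of~$u_i$, and $u_i$ does
not confine~$C_i$. By~(R3), the set
\[
O_i=K(u_i)\setminus\var(C_i)
\]
therefore has fewer than $t$ fixed variables and fewer than $jb$ free
variables. By (R1) and~(R2), it follows that $K(u_i)$ has at most
$D=W+t+jb$ variables, of which at most $\tau+2+t\le2\tau$ are fixed.

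Consider one of the $r+1$ trees. Let $M$ consist of the nodes~$u_i$ in
this tree and their ancestors. Call a node of~$M$ \emph{branching} if
both of its children are in~$M$. The following claim is our only use of
consistency.

\begin{clm}\label{clm:omit}
If $u_i$ lies in the left subtree of a branching node, then the pivot
variable of that node belongs to~$O_i$.
\end{clm}
\begin{proof}
The walk visits both subtrees of the branching node. The left subtree
immediately precedes the right one, so the walk passes from the right
subtree to the left subtree in a single move. This move cannot go from a
node to its child, so it joins two occurrences of the same clause. By
consistency, a clause that occurs in both subtrees does not mention the
pivot variable. By~($*$), neither does~$C_i$.
\end{proof}

Every leaf of~$M$ is some~$u_i$. On the path to it, list separately the
nodes with fixed pivots and the nodes with free pivots. In each list,
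record the positions of the branching nodes at which the path turns left.
The two records determine the leaf, since the paths to two different
leaves separate at a branching node where exactly one of them turns left.
By Claim~\ref{clm:omit}, the first record consists of fewer than $t$
positions out of at most $2\tau$, and the second of fewer than $jb$
positions out of at most~$D$. Each path has at most $D+1$ nodes, so
\[
|M|\;\le\;\Bigl(\frac{2e\tau}{t}\Bigr)^{t}\,(D+1)^{jb+1}.
\]
For large~$b$, the first factor is at most
$(2\log b)^{5\tau/\log b}\le2^{\gamma\tau}$. Since $D+1\le b^{17}$, the
second factor is $2^{O(b^{10}\log b)}$. Summing over the trees gives
\[
\lfloor L/g\rfloor\;\le\;3\,(r+1)\,2^{\gamma\tau}\,2^{O(b^{10}\log b)} .
\]
Now $\log g=O(j\log n)=O(b^{14})$ and $\log L=b^{15}-O(b^9)$, while
$2^\tau\le TS$. Therefore
\[
(r+1)\,T^\gamma\;\ge\;S^{1-\gamma-O(1/b)} .
\]
This completes the proof of Theorem~\ref{thm:lower}.\qed

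\medskip

Two limits of Theorem~\ref{thm:lower} should be noted. The size bound is
only slightly superpolynomial, and it is proved for clauses whose width
grows with~$S$. Also, it concerns depth-first search. A solver that
backjumps to assert a learned literal may later repeat a decision that it
has already tried, and Claim~\ref{clm:omit} does not apply to it. We do
not know how many restarts such a solver needs.

\end{document}
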